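\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SSu}{SS}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\hG}{\widehat{G}}
\newcommand{\g}{\mathfrak{g}}
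\newcommand{\hg}{\widehat{\mathfrak{g}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bV}{\mathbf{V}}

\title[Whittaker coefficients of wildly ramified cusp forms]{Whittaker coefficients of wildly ramified cusp forms over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a split adjoint group over a global function field whose characteristic does not divide the order of the Weyl group. We prove the Lapid--Mao formula for every generic cuspidal representation of $G$ whose Galois parameter has Zariski dense image and finite local monodromy. Wild ramification of any depth is allowed. Every such parameter belongs to exactly one generic cuspidal representation. No stabilization of the trace formula is assumed.
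\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\textbf{Context.} Let $K=\F_q(X)$ be a global field of characteristic $p$, and let $G$ be a split adjoint group over $K$. V.~Lafforgue \cite{VLaf} has attached Galois parameters $\sigma:\Gamma_K\to\hG(\Ql)$ to the cuspidal automorphic representations of $G$. Conversely, an irreducible parameter should determine a distinguished cuspidal representation $\Pi$, and even the size of the cusp forms in it. To state this, let $N$ be a maximal unipotent subgroup, let $\psi$ be a non-degenerate character of $N(K)\backslash N(\A)$, and put
\[ W(\varphi)=\int_{N(K)\backslash N(\A)}\varphi(n)\psi(n)^{-1}dn,\qquad (\varphi,\varphi')=\int_{G(K)\backslash G(\A)}\varphi\,\overline{\varphi'}, \]
using probability measures. When the centralizer of $\sigma$ is the centre of $\hG$, the function field form of the conjecture of Lapid and Mao \cite[Conjecture 1.1]{LM}, which sharpens a conjecture of Sakellaridis and Venkatesh \cite{SV}, reads
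\begin{equation}\label{LM}
|W(\varphi)|^2=\frac{\Delta_G^S(1)}{L^S(1,\sigma,\Ad)}\int^{\mathrm{st}}_{N(K_S)}(\Pi(n)\varphi,\varphi)\,\psi(n)^{-1}dn .
\end{equation}
Here $S$ is a large finite set of places and $\varphi\in\Pi$ is unramified outside $S$. The factor $\Delta_G^S(1)$ is $\prod_i\zeta^S_K(d_i)$, where the $d_i$ are the degrees of the Weyl group. The stable integral is the common value of the integrals over all large compact open subgroups, and its measure is the one that induces the probability measure on $N(K)\backslash N(\A)$ when $\vol N(\cO_v)=1$ for $v\notin S$.

For $\mathrm{GL}_n$ the conjecture follows from Rankin--Selberg theory \cite{LM,SV}. Over number fields there are results, proved by descent or by the theta correspondence, for metaplectic, symplectic and orthogonal groups and for $G_2$ \cite{LM2,LMM,G2}. These methods apply to particular groups. For general $G$ and everywhere unramified $\sigma$, the geometric Langlands correspondence explains the adjoint $L$-value as a trace on the endomorphisms of a Hecke eigensheaf; see \cite{BZSV}. We know of no such correspondence for wildly ramified parameters.

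Beuzart-Plessis, Harris and Thorne \cite{BHT} pass from unramified to ramified parameters by solvable descent. Assuming the stabilization of the twisted trace formula over function fields, they show that every irreducible local parameter comes from a generic supercuspidal representation. They point out that their method should also lead to a global correspondence for parameters that are finite on inertia \cite[Remark 6.2]{BHT}. Identities of traces only see the isomorphism class of $\Pi$, however. They do not decide whether $W$ vanishes on $\Pi$.

\textbf{Results of this paper.} We prove \eqref{LM} with no bound on the wild ramification.

\begin{theorem}[Theorem \ref{main}]\label{intro}
Let $G$ be a split adjoint group over $K$, and let $\sigma:\Gamma_K\to\hG(\Ql)$ be continuous and almost everywhere unramified. Suppose that:
\begin{enumerate}
\item $p$ does not divide the order of the Weyl group of $G$;
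\item $\sigma$ has Zariski dense image, and the image of every inertia group is finite.
\end{enumerate}
Then the space of cusp forms on $G$ has exactly one irreducible subrepresentation $\Pi$ with parameter $\sigma$ whose local components are all generic. This representation is globally generic and satisfies \eqref{LM}.
\end{theorem}

We also show that the normalized cusp forms in $\Pi$ come from a pure perverse Hecke eigensheaf. As a consequence of Theorem \ref{intro}, the main theorem of \cite{BHT} holds for split adjoint groups without its hypotheses on the trace formula (Corollary \ref{local}). A form of local surjectivity after unramified base change has been obtained in a different way by Cotner and Feng \cite[\S10.3]{CF}.

Theorem \ref{intro} is not the whole conjecture. We do not treat other isogeny types, small $p$, parameters with smaller image, or infinite local monodromy (for example, Steinberg components). The deepest result that we use is the unramified geometric Langlands equivalence in characteristic $p$. It was established on a union of components by Gaitsgory and Raskin \cite{GR} and completed in the preprint \cite{OA}.

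\textbf{Methods.} We work over all the fields $K_n=K\F_{q^n}$ at once. Let $c_n$ be the ratio of the right side of \eqref{LM} to the left side, for $\sigma|_{\Gamma_{K_n}}$. We show that $c_n$ is a linear recurrence, that $c_n\to1$, and that $c_n^{-1}$ is integral outside a finite set of primes independent of $n$. A theorem of P\'olya then forces $c_n=1$ for every $n$. There are three ingredients.

The first is multiplicity one. We follow the descent of \cite{BHT}, but we compare the two trace formulas one rational class at a time. This is possible when the cyclic extension lies in a cyclic extension of sufficiently divisible degree, and it makes stabilization unnecessary. The local input is Kottwitz's argument \cite{Kot}. Non-elliptic terms are removed with regular functions, in the manner of Flicker and of Labesse \cite{Lab}.

The second is an eigensheaf with Whittaker coefficient $1$. We choose a cover of $X$ on which $\sigma$ is unramified, degenerate it to several copies of $X$ glued at the ramified points, and take nearby cycles. Specialization of eigensheaves is used in \cite{GR,OA}, and some tamely ramified eigensheaves are constructed in \cite{OA2}. What we need is that the Whittaker coefficient commutes with nearby cycles. We deduce this from a microlocal formula for the coefficient, whose model in characteristic $0$ is due to Nadler--Taylor \cite{NT} and F\ae rgeman--Raskin \cite{FR}; see \cite{FK} for families. Deformations of the eigensheaf then show that its norm is divisible by the adjoint $L$-value.

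The third is the opposite divisibility. It comes from the inequality between congruence ideals and cotangent spaces used by Wiles \cite{Wil}.

\textbf{Structure of this paper.} In \S\ref{s2} we collect facts on parameters and reduce \eqref{LM} to a statement about one vector. The trace identity is proved in \S\ref{s3}, and multiplicity one in \S\ref{s4}. The next three sections are geometric: \S\ref{s5} studies the Whittaker coefficient, \S\ref{s6} the structure of eigensheaves, and \S\ref{s7} their construction. We prove the main theorem in \S\ref{s8} and give the local application in \S\ref{s9}.

\subsection{Notation}
Theorem \ref{intro} is compatible with products, so we take $G$ to be simple. We fix a pinning, with Borel subgroup $TN$. We write $w$ for the order of the Weyl group and always assume $p\nmid w$. The Lie algebra $\g=\bigoplus_j\g_j$ is graded by height, and is identified with its dual by an invariant form. We fix $\ell\ne p$, an isomorphism $\Ql\cong\mathbb{C}$, and a non-trivial character $\psi_0$ of $\F_p$, with Artin--Schreier sheaf $\cL_\psi$. The centre of $\hG$ is denoted $Z_{\hG}$; its order divides $w$.

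Complexes are $\Ql$-complexes, bounded and constructible on each quasi-compact open substack. We write $\D$ for Verdier duality and $\langle i\rangle$ for $[i](i/2)$. The Hecke functor attached to a representation $V$ of a power of $\hG$ is $H_V$, and $\sigma_V$ is the corresponding local system.

\section{Review of parameters and types}\label{s2}

\subsection{Parameters}
Fix $\sigma$ as in Theorem \ref{intro}, and a non-empty finite set $S$ of places containing those where $\sigma$ ramifies. Put $U=X-S$ and $\overline U=U_{\overline\F_q}$. Let $\cA_\sigma$ be the space of cusp forms that are unramified outside $S$ and have the Hecke eigenvalues of $\sigma$ there. It is a semisimple admissible $G(K_S)$-module. We use the following facts.

\begin{enumerate}
\item[(a)] A semisimple parameter with the same Satake parameters as $\sigma$ at a set of places of density one is conjugate to $\sigma$ \cite[Proposition 6.4]{BHKT}. Thus the component at $v$ of a constituent of $\cA_\sigma$ has Genestier--Lafforgue parameter $\sigma|_{W_{K_v}}^{ss}$. These local parameters are compatible with parabolic induction \cite{GL}.
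\item[(b)] If $V$ is irreducible, then $\sigma_V$ is geometrically irreducible and pure of weight $0$ \cite{LLaf}. Hence the adjoint $L$-value over $K_n$ is
\begin{equation}\label{Ln}
L_n=\det\bigl(1-q^{-n}\Frob^n\mid H^1_c(\overline U,\sigma_{\hg})\bigr)=\det\bigl(1-\Frob^{-n}\mid H^1(\overline U,\sigma_{\hg})\bigr).
\end{equation}
By Deligne's bounds, $L_n\neq0$ and $L_n\to1$ as $n\to\infty$.
\item[(c)] If the residue field has more than $5$ elements, an irreducible representation of $G(K_v)$ with pure unramified parameter is a constituent of an unramified principal series. This is \cite[Theorem 1.4(i)]{GHS}, which applies by \cite{Fin}.
\item[(d)] If $\sigma$ is everywhere unramified, the everywhere unramified forms in $\cA_\sigma$ span a space of dimension at most $1$ \cite{GR}, \cite[Theorem 6.1]{BHT}.
\end{enumerate}

\begin{lemma}\label{toral}
Let $\phi:W_{K_v}\to\hG$ be a bounded semisimple parameter such that the image $A$ of inertia has order prime to $w$. Then $\phi(\Frob^w)$ centralizes $A$. If $\phi(\Frob)$ centralizes $A$, then $\phi$ is dual to a character $\chi$ of $T(K_v)$, and the principal series $I(\chi)$ is irreducible.
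\end{lemma}

\begin{proof}
If $A'$ is a subgroup of a torus, of order prime to $w$, then its centralizer is a Levi subgroup \cite[Lemma 2.6]{BHT}. The quotient of its normalizer by its centralizer is a subquotient of the Weyl group. The image of wild inertia is a $p$-group, so it lies in a torus. Applying these remarks first to that image and then to $A$ gives every assertion but the last. Since $\hG$ is simply connected, the centralizer of $\phi(\Frob)$ in the Levi subgroup $Z_{\hG}(A)$ is connected. So the $R$-group of $I(\chi)$ is trivial, as in \cite[Lemma 2.5]{BHT}.
\end{proof}

\subsection{Types}
Since $G$ is adjoint, all choices of $\psi$ are conjugate under $T(K)$. We take the one defined by $\psi_0$, the pinning and a rational differential $\eta\ne0$, and we enlarge $S$ to contain the divisor of $\eta$. For $m\ge1$ and $v\in S$, choose $a_v\in T(K_v)$ on which each simple root has valuation $-2m-\operatorname{ord}_v\eta$. Put
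\[ J_m=\prod_{v\in S}a_v\ker\bigl(G(\cO_v)\to G(\cO_v/\mathfrak{m}_v^m)\bigr)a_v^{-1}=J_m^-J_m^+, \]
where $J_m^+\subset N(K_S)$ and $J_m^-$ lies in the opposite Borel subgroup. The groups $J_m^-$ decrease, and the groups $J_m^+$ increase to $N(K_S)$. Let $\psi_m$ be the character of $J_m$ that is trivial on $J_m^-$ and equal to $\psi$ on $J_m^+$, and let $e_m$ be its idempotent. These are Rodier's types. By \cite[Propositions 4.5 and 4.6]{BHT}, for $m$ larger than a constant depending on $G$,
\begin{equation}\label{rodier}
e_me_{m+1}e_m=[J_{m+1}^+:J_m^+]^{-1}e_m,\qquad \dim e_m\pi\le\dim\Hom_{N(K_S)}(\pi,\psi)
\end{equation}
for all irreducible $\pi$. For a given $\pi$, equality holds when $m$ is large.

Fix a large $m$. Put $Z=mS$ and $\cM=\omega_X(2Z)$, and set
\begin{equation}\label{dh}
d=(g_X-1+\deg Z)\dim G,\qquad h=\sum_{j\ge1}\dim\g_j\cdot h^0(\cM^j(-Z)).
\end{equation}
Let $\|\varphi\|$ be the $L^2$-norm for the Haar measure with $\vol(J_m\prod_{v\notin S}G(\cO_v))=1$.

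\begin{lemma}\label{reduce}
Let $\Pi$ be an irreducible space of cusp forms with parameter $\sigma$, and let $\varphi\in e_m\Pi$ be non-zero and unramified outside $S$. Then \eqref{LM} holds for $\Pi$ if and only if
\[ \|\varphi\|^2=|Z_{\hG}|\,q^{d-h}L^S(1,\sigma,\Ad)\,|\varphi(1)|^2. \]
\end{lemma}

\begin{proof}
We have $H^1(X,\cM^j(-Z))=0$ for $j\ge1$. So $J_m^+\prod_{v\notin S}N(\cO_v)$ maps onto $N(K)\backslash N(\A)$, and meets $N(K)$ in a group of order $q^h$. Hence $W(\varphi)=\varphi(1)$ and $\vol J_m^+=q^h$.

For $m'\ge m$, the average of $\varphi$ over $J_{m'}^+$ against $\psi^{-1}$ is $e_{m'}\varphi=e_{m'}\cdots e_{m+1}\varphi$. By \eqref{rodier}, $(e_{m'}\varphi,\varphi)=[J_{m'}^+:J_m^+]^{-1}(\varphi,\varphi)$. The stable integral therefore equals $q^h(\varphi,\varphi)\neq 0$. The Tamagawa number of $G$ is $|Z_{\hG}|$ \cite{BD}, so $\|\varphi\|^2=|Z_{\hG}|q^d\Delta_G^S(1)(\varphi,\varphi)$. Thus the displayed equality is \eqref{LM} for $\varphi$. This suffices, because both sides of \eqref{LM} are Hermitian forms on the line of $(N(K_S),\psi)$-coinvariants of $\Pi_S$.
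\end{proof}

\section{Comparison of traces}\label{s3}

In this section $L/K$ is cyclic of prime degree $r$. We assume that $L$ lies in a cyclic extension $\widetilde L/K$ of degree $rw$, unramified outside $S$, and we fix a generator $\theta$ of $\Gal(\widetilde L/K)$.

\subsection{Strong matching}
Let $F$ be $K$ or a completion of $K$. Let $\gamma\in G(F)$ be strongly regular, with centralizer $T_\gamma$. This torus is split by a Galois extension of degree dividing $w$, so $w$ kills $H^1(F,T_\gamma)$.

A \emph{root} of $\gamma$ over $L$ is a $T_\gamma$-torsor over $L\otimes F$ together with a $\theta$-semilinear automorphism whose $r$-th power is $\gamma$. Roots form a gerbe over $F$ banded by $T_\gamma$. Roots over $\widetilde L$ are defined in the same way, with $rw$ in place of $r$. The norm of torsors from $\widetilde L$ to $L$ is a morphism of gerbes, which induces the $w$-th power map on the band. Call a root over $L$ \emph{distinguished} if it is the norm of a root over $\widetilde L$. Any two distinguished roots are isomorphic.

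Let $\mathcal C(\gamma)$ be the set of isomorphism classes of $G$-torsors over $F$ with an automorphism stably conjugate to $\gamma$. Let $\mathcal C'(\gamma)$ be the set of isomorphism classes of $G$-torsors over $L\otimes F$ with a $\theta$-semilinear automorphism whose $r$-th power is stably conjugate to $\gamma$. Then $\mathcal C(\gamma)=H^1(F,T_\gamma)$, and twisting a given root by the elements of this group defines a bijection $\mathcal C(\gamma)\to\mathcal C'(\gamma)$. If $F$ is local, we regard orbital integrals and twisted orbital integrals as functions on these sets, equal to $0$ on non-trivial torsors.

Test functions $f$ on $G(K_v)$ and $f'$ on $G(L_v)$ \emph{match strongly} if the following holds for every strongly regular $\gamma$. If $\gamma$ has a distinguished root, their orbital integrals correspond under the bijection that it defines. Otherwise their orbital integrals vanish on $\mathcal C(\gamma)$ and $\mathcal C'(\gamma)$. In particular, $f$ is then a base change transfer of $f'$ in the usual sense.

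\begin{lemma}\label{match}
The following pairs match strongly.
\begin{enumerate}
\item[(i)] For $v$ unramified in $\widetilde L$: the units of the spherical Hecke algebras.
\item[(ii)] For $v$ split in $\widetilde L$: $f'=f_1\otimes\dots\otimes f_r$ and $f=f_1*\dots*f_r$.
\item[(iii)] For $r\ne p$: the idempotents of the types for $K_v$ and $L_v$ in \cite[Theorem 4.1]{BHT}. (If $v$ splits in $L$, take $r$ copies of the type for $K_v$.)
\item[(iv)] Any $f$ supported close enough to $1$, and a suitable $f'$ supported close to $1$.
\item[(v)] Any $f$ supported on strongly regular conjugates of elements of $N_{\widetilde L/K}T(\widetilde L_v)$, and a suitable $f'$ supported on twisted conjugates of elements of $N_{\widetilde L/L}T(\widetilde L_v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We recall the argument of \cite{Kot}. Both sides vanish unless $\gamma$ generates a bounded subgroup, so assume that it does. Let $\breve F$ be the completed maximal unramified extension of $F=K_v$. Choose $a\in\mathbb Z$ such that Frobenius permutes the factors of $\widetilde L\otimes\breve F$ as $\theta^a$ does. Consider a torsor over $L\otimes\breve F$ with a $\theta$-semilinear automorphism $\delta$ and a commuting Frobenius structure $\Phi$. Restricting to one factor, this is the same as a torsor over $\breve F$ with the automorphism $\delta^r$ and the commuting Frobenius structure $\delta^{-a}\Phi$. Since $\gamma$ is bounded, $\Phi$ has slope zero exactly when $\delta^{-a}\Phi$ does. So we obtain an equivalence over $F$, both for $T_\gamma$-torsors and for $G$-torsors.

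This equivalence preserves the sets of stable integral structures, which the two orbital integrals count. It is defined by the root corresponding to the trivial $T_\gamma$-torsor. That root is the norm of the root over $\widetilde L$ given by the same construction with the same $a$.

(ii) Use the map $(\delta_i)\mapsto\delta_1\cdots\delta_r$. It is defined by the root $(\gamma,1,\dots,1)\theta$, which is distinguished.

For (iii) and (iv), recall that orbital integrals are the densities of the measures $f\,dg$ and $f'\,dg'$ on the spaces of classes; compare \cite[Proposition 3.2]{BHT}.

(iii) By \cite[Proposition 4.2 and Lemma 4.3]{BHT}, there is a measure on a pro-$p$ subgroup of $G(K_v)$ whose image under $x\mapsto x^r$ is $f\,dg$, and whose average over twisted conjugations is $f'\,dg'$. The root $x\theta$ of $x^r$ is the norm of $x^{1/w}\theta$. If $v$ splits in $L$, the same root defines the map used in (ii).

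(iv) Let $\exp$ be the local inverse at $0$ of an equivariant map $G\to\g$, defined near $1$, whose differential is the identity \cite{BR}. Choose $c\in L_v$ of trace $1$, and put $\delta(x)=\exp(cx)$ for small $x\in\g(K_v)$. If $x$ is regular semisimple, equivariance shows that $\delta(x)$ lies in the torus centralizing $x$. By continuity, the norm $\gamma(x)$ of $\delta(x)$ lies in $G(K_v)$ for all small $x$. The map $x\mapsto\gamma(x)$ is an equivariant local isomorphism.

The map $(g,x)\mapsto g\delta(x)\theta(g)^{-1}$ is submersive at $(1,0)$, because $L_v=(1-\theta)L_v+cK_v$. Let $f'\,dg'$ be the image under this map of the product of a smooth probability measure near $g=1$ and the pull-back of $f\,dg$. There are finitely many conjugacy classes of maximal tori, since $p\nmid w$, and in each of them the norms from $\widetilde L_v$ form an open subgroup. So the root $\delta(x)\theta$ is distinguished when $x$ is small enough.

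(v) Here $T_\gamma$ is split, so $\mathcal C(\gamma)$ and $\mathcal C'(\gamma)$ have one element, and the root is distinguished. The function $f'$ exists because twisted conjugation and the norm map of $T$ are submersive on the regular set.
\end{proof}

\subsection{The trace identity}

\begin{proposition}\label{trace}
For each $v\in S$ let $(f_v,f_v')$ be a pair of type \textup{(iii)}, \textup{(iv)} or \textup{(v)}, and put $f=\bigotimes f_v$ and $f'=\bigotimes f'_v$. Writing $\sigma_L=\sigma|_{\Gamma_L}$, we have
\[ \tr(f\mid\cA_\sigma)=\tr(f'\theta\mid\cA_{\sigma_L}). \]
\end{proposition}

\begin{proof}
Choose a place $u\notin S$ split in $\widetilde L$. Fix levels for $K$ and $L$ that are Iwahori above $u$, maximal elsewhere outside $S$, and small enough for $f$ and $f'$ at $S$.

\emph{Spectral sides.} Let $\mathcal H$ be the spherical Hecke algebra of $G(\A_L)$ at the places outside $S\cup\{u\}$ that split in $\widetilde L/K$. It acts on automorphic forms over $L$, and through (ii) on automorphic forms over $K$. At our levels, each $L^2$-spectrum lies in a finite union of families of representations induced from cuspidal ones. Each family has Zariski closed image in $\operatorname{Spec}\mathcal H$.

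By \S\ref{s2}(a), a member with the $\mathcal H$-eigenvalues of $\sigma$ has a parameter that agrees with $\sigma$ on $\Gamma_{\widetilde L}$. It is therefore cuspidal. Its parameter is a twist of $\sigma$, or of $\sigma_L$, by a homomorphism from $\Gal(\widetilde L/K)$, or from $\Gal(\widetilde L/L)$, to $Z_{\hG}$. In both cases there are $|Z_{\hG}|$ twists. We can thus choose $t\in\mathcal H$ that acts on both $L^2$-spaces as the projection onto these twists. The corresponding characters of $G(\A)$ and $G(\A_L)$ are $\theta$-invariant, and trivial on the supports of $f$ and $f'$. So all twists contribute equally to the traces.

At $u$ take the characteristic function $f_u$ of the Iwahori double coset of a strictly dominant cocharacter $\lambda$. Take $f'_u=f_u\otimes1\otimes\dots\otimes1$, where $1$ is the unit of the Iwahori--Hecke algebra. By Lemma \ref{toral}, only one representation $I(\chi_u)$ contributes at $u$. The trace of $f_u$ on it is a non-zero multiple of the sum of $\chi_u$ over the Weyl orbit of $\lambda$. Choose $\lambda_0$ strictly dominant and not orthogonal to any Weyl conjugate of a fundamental weight. Then take $\lambda=M\lambda_0$, with $M$ large and such that this sum is non-zero. It now suffices to show that $tf_uf$ and $tf_u'f'\theta$ have the same trace on the $L^2$-spaces. These operators have finite rank and cuspidal image, so their traces are the integrals of their kernels over the diagonal.

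\emph{Geometric sides.} Let $\gamma\in G(K)$ contribute to the first kernel, or be a norm of an element contributing to the second. (Norms exist as in \cite[Lemma 3.1]{BHT}.) At $u$ it is conjugate to an element of $T(K_u)$ of valuation $\lambda$, so it is strongly regular. Suppose that $T_\gamma$ is isotropic. Its Galois group then fixes a Weyl conjugate of a fundamental weight. The product formula bounds $|\langle\varpi,\lambda\rangle|$ independently of $M$, for some such conjugate $\varpi$. This is impossible for large $M$. So every contributing $\gamma$ is elliptic.

The Hasse principle holds for $G$ over $K$ and over $L$ \cite{Har}. The two traces are therefore the finite sums
\[ \sum_\gamma\vol(T_\gamma(K)\backslash T_\gamma(\A))\sum_{x}\prod_vO_{x_v}, \]
where $\gamma$ runs over stable classes, $x$ runs over the global set $\mathcal C(\gamma)$ or $\mathcal C'(\gamma)$, and $O$ denotes the orbital or twisted orbital integral. By Lemma \ref{match}, the term of $\gamma$ vanishes on both sides unless $\gamma$ has a distinguished root $c_v$ at every place. In that case the two terms agree, provided that some global root is isomorphic to $c_v$ for all $v$.

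To find one, represent the gerbe of roots over $\widetilde L$ by a $2$-cocycle $z$ with values in $T_\gamma(K^s)$. The local roots over $\widetilde L$ can be chosen integral at almost all places. They give an adelic $1$-cochain $b$ with coboundary $z$. The gerbe of roots over $L$ is represented by $z^w$, and the family $(c_v)$ by $b^w$. Now $b$ defines a class in $H^1(K,T_\gamma(\A\otimes K^s)/T_\gamma(K^s))$. This group is inflated from a splitting field of $T_\gamma$, so it is killed by $w$. Hence $b^w$ is the product of a global cochain and an adelic coboundary. The global cochain is the required root.
\end{proof}

\section{Descent and multiplicity one}\label{s4}

\begin{theorem}\label{mult}
We have $\dim\Hom_{N(K_S)}(\cA_\sigma,\psi)\le1$. In particular, $\dim e_m\cA_\sigma\le1$.
\end{theorem}

\begin{proof}
We first build a tower $K\subset K^{(1)}\subset K^{(2)}\subset K^{(3)}\subset K^{(4)}$. Let $e$ be the $w$-primary part of a common multiple of the orders of the inertia images.
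\begin{itemize}
\item Put $K^{(1)}=K(\mu_{ew})$. Every prime smaller than a prime factor of $w$ divides $w$, so this extension has degree prime to $p$.
\item Put $K^{(2)}=K^{(1)}(a^{1/e})$, where $a$ is a uniformizer at all places above $S$. The inertia images now have order prime to $w$.
\item Let $K^{(3)}$ be the constant extension of $K^{(2)}$ whose degree is a large power of $w$. By Lemma \ref{toral}, over $K^{(3)}$ and its extensions each local parameter is dual to a character $\chi_v$ with $I(\chi_v)$ irreducible.
\item By class field theory, choose $K^{(4)}/K^{(3)}$ abelian of degree prime to $w$, such that $\sigma$ is everywhere unramified over $K^{(4)}$.
\end{itemize}
Refine the tower into cyclic steps of prime degree $r$. Each step lies in a cyclic extension of degree $rw$. For a constant step use a constant extension. For a Kummer step extract an $rw$-th root. If $r\nmid w$, compose with the constant extension of degree $w$. Enlarge $S$ to contain the ramification of all these extensions. This can only increase the dimension that we want to bound, since the unramified components are irreducible principal series.

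We claim that, over each field between $K^{(3)}$ and $K^{(4)}$, the space $\cA_\sigma$ is zero or isomorphic to $I=\bigotimes_{v\in S}I(\chi_v)$. Over $K^{(4)}$ this follows from \S\ref{s2}(c) and (d). We descend one step, following \cite[\S8.1]{BHT}. By \cite[Proposition 8.2]{BHT}, the twisted trace of $f'$ on the principal series upstairs is the trace of a transfer $f$ on the principal series $I$ downstairs. Proposition \ref{trace} thus gives
\[ \tr(f\mid\cA_\sigma)=\epsilon\tr(f\mid I) \]
for functions of types (iv) and (v), where $\epsilon$ is zero or a root of unity. Type (iv) shows that $\dim\cA_\sigma^J=\epsilon\dim I^J$ for all small compact open subgroups $J$. So either $\cA_\sigma=0$ or $\epsilon=1$. In the second case, type (v) and Casselman's formula for characters on contracting elements show that some constituent of $\cA_\sigma$ has a non-zero Jacquet module along $N(K_S)$. By \S\ref{s2}(a) this constituent is $I$. Comparing dimensions gives $\cA_\sigma\cong I$.

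The remaining steps have degree prime to $p$, and we use type (iii). By \cite[Theorem 4.1]{BHT}, a deep enough type occurs at most once in a generic representation and never in a non-generic one, and it occurs in any given generic representation. By induction, the twisted trace is the trace of $\theta$ on a space of dimension at most $1$. The ordinary trace is the multiplicity of the type in $\cA_\sigma$. So this multiplicity is at most $1$ for all deep types.
\end{proof}

\section{The Whittaker stalk}\label{s5}

\subsection{Level structures}\label{level}
Let $B$ be a point or a smooth curve over $\overline\F_q$. Let $C\to B$ be a flat projective family of reduced, connected Gorenstein curves. Let $Z\subset C$ be a relative effective Cartier divisor such that $C^\circ=C-Z$ is smooth over $B$, and such that $Z$ and $\cM=\omega_{C/B}(2Z)$ are relatively ample. Define $d$ and $h$ by \eqref{dh}, using the arithmetic genus.

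Let $E_0=\rho^\vee(\cM)$, so that $\g_{E_0}=\bigoplus_j\g_j\otimes\cM^j$. The pinning gives a regular nilpotent element $\mathsf f\in\g_{-1}$, which we view as a section of $\g_{E_0}\otimes\cM$. Let $\Bun_Z$ classify $G$-bundles on the fibres of $C$ with an isomorphism to $E_0$ along $Z$. The map $\Bun_{2Z}\to\Bun_Z$ is a torsor under the sections of $\g_{E_0}(-Z)|_Z$. Pushing out by $\chi=\operatorname{Res}\langle\mathsf f,\cdot\rangle$ gives a $\Ga$-torsor
\[ Y\to\Bun_Z. \]
The stack $Y$ is smooth over $B$, of relative dimension $d+1$, and $E_0$ defines a section $y_0$. A \emph{$\psi$-complex} is a $(\Ga,\cL_\psi)$-equivariant complex on $Y$. These definitions make sense over any base field. For $C=X$ and $Z=mS$, the trace function of a Weil $\psi$-complex is a $(J_m,\psi_m)$-equivariant automorphic function, unramified outside $S$.

The cotangent vectors of a fibre of $Y$ are the Higgs fields $\phi\in H^0(\g_E\otimes\cM)$ whose restriction to $Z$ is a scalar multiple of $\mathsf f$. Call $\cF$ \emph{Hecke-lisse} if, for each irreducible $V$, the complex $H_V(\cF)$ on $Y\times_BC^\circ$ is the external product of a complex on $Y$ and a lisse sheaf on $C^\circ$.

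We use the singular support of \cite{Bei} and the Milnor formula of \cite[Theorem 5.9]{Sai}; for $\Ql$-coefficients see \cite{UYZ}. The next proof adapts \cite[\S20]{AGKRRV}.

\begin{proposition}\label{nilp}
If $\cF$ is Hecke-lisse, the Higgs field of every covector in $\SSu(\cF)\subset T^*Y$ is nilpotent.
\end{proposition}

\begin{proof}
Suppose that $\xi\in\SSu(\cF)$ lies over $y$, and that its Higgs field is not nilpotent at a point $x\in C^\circ$. Write the field as $A(t)dt$ near $x$. The centralizer $M$ of the semisimple part of $A(0)$ is a Levi subgroup, and $\ad A(0)$ is invertible on $\g/\mathfrak m$. After changing the trivialization we may assume $A\in\mathfrak m[[t]]$. The invariant form is non-degenerate on the centre of $\mathfrak m$. So there is a cocharacter $\lambda$ with centralizer $M$ such that $\langle d\lambda,A(0)\rangle\ne0$. The last condition depends only on $\lambda$ modulo $p$, so a fixed finite set of cocharacters suffices for all $\xi$.

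Let $V$ have extreme weight $\lambda$. Let $\mathcal H$ be the closed Hecke stack defining $H_V$, with maps $p_1:\mathcal H\to Y$ and $p_2:\mathcal H\to Y\times_BC^\circ$. On its open stratum both maps are smooth and the Satake sheaf is constant. At a point of this stratum, a covector $p_1^*\xi$ has the form $p_2^*\xi'$ exactly when its Higgs field is regular on the modified bundle. Equivalently, the point is a zero of the vector field that the Higgs field defines on the Schubert cell.

Let $z$ be the modification of $y$ at $x$ by $t^\lambda$. It preserves $A$, so $p_1^*\xi=p_2^*\xi'$ at $z$. Moving $x$ with the modified bundle fixed deforms $y$ by the polar part $\pm d\lambda/t$. Hence the component of $\xi'$ along $C^\circ$ is $\pm\langle d\lambda,A(0)\rangle\neq0$. The tangent space to the Schubert cell at $t^\lambda$ is a quotient of lattices in $(\g/\mathfrak m)((t))$, on which $\ad A$ is invertible. So $z$ is an isolated zero, both among the modifications of $y$ at $x$ and in its fibre under $p_2$.

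Pass to smooth affine charts, and let $n$ be the dimension of the chart of $Y\times_BC^\circ$. Since $\SSu(\cF)$ has half the dimension of $T^*Y$, the set
\[ \Lambda=\{(z',\xi''):p_2^*\xi''\in\SSu(p_1^*\cF)_{z'}\} \]
has dimension at most $n$ near $(z,\xi')$. Choose a function $g$ on the chart with $dg=\xi'$ at $p_2(z)$, and add to it a general polynomial of degree at most $3$ vanishing to second order there. Such polynomials take every value of the differential at every other point. Counting dimensions in $\Lambda$, we see that $z$ is an isolated characteristic point of $g\circ p_2$.

The characteristic cycle of a perverse sheaf is effective, with support the singular support, and vanishing cycles are $t$-exact. So the Milnor formula shows that the vanishing cycles of $p_1^*\cF$ for $g\circ p_2$ are non-zero at $z$, which is isolated in their support. Since $p_2$ is proper, they are a direct summand of the vanishing cycles of $H_V(\cF)$ for $g$ at $p_2(z)$. But the latter are zero, because $\cF$ is Hecke-lisse and $dg$ has a non-zero component along $C^\circ$.
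\end{proof}

\subsection{Exactness and duality}
For a $\psi$-complex $\cF$ put
\[ \cW(\cF)=y_0^*\cF\langle h-d-1\rangle. \]

\begin{theorem}\label{stalk}
Let $\cF$ be a Hecke-lisse $\psi$-complex. If $\cF$ is perverse, so is $\cW(\cF)$. \'Etale locally on $B$, there is a natural isomorphism $\cW(\D\cF)\cong\D\cW(\cF)$.
\end{theorem}

\begin{proof}
The group $\Gm$ acts on the level structures through $\rho^\vee$. It fixes $y_0$, commutes with the Hecke functors, and acts on $\Ga$ with weight $1$. The cotangent space of $\Bun_Z$ at the base point is
\[ \bV^*=\bigoplus_{j\ge0}\g_j\otimes H^0(\cM^{j+1}(-Z)), \]
and $\Gm$ acts with weight $-j$ on the corresponding summand $\bV_j$ of its dual $\bV$. The automorphism group of the base point is the group $\mathfrak U$ of sections of $N_{E_0}$ that are trivial on $Z$. It is smooth of dimension $h$.

\'Etale locally on $B$, choose an affine $\Gm$-scheme $\mathcal V$ with a fixed section $0$, a smooth equivariant map $\mathcal V\to\Bun_Z$ of relative dimension $h$ taking $0$ to the base point, and an equivariant \'etale map $\mathcal V\to\bV$ for which $0$ is the preimage of the origin. For instance, take a slice to the orbit of the base point in $\Bun_{MZ}$, which is an algebraic space near that point when $M$ is large. The pull-back of $Y$ to $\mathcal V$ is $\A^1\times\mathcal V$. The pull-back of $\cF\langle h\rangle$ has the form $\cL_\psi\langle1\rangle\boxtimes P$.

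\emph{Step 1: microlocalization.} Let $\widetilde\cF=\mathrm{act}_!\,\mathrm{pr}^*\cF\langle1\rangle$ be the average of $\cF$ over $\Gm$. It is Hecke-lisse. Let $\widetilde P$ be the pull-back of $\widetilde\cF\langle h\rangle$ to $\A^1\times\mathcal V$. Its Fourier transform in the first variable is the extension by zero, from $\{\xi\neq0\}$, of the equivariant complex whose restriction to $\xi=1$ is $P\langle1\rangle$.

Let $\Sp\widetilde P$ be the Verdier specialization \cite{Ver} along the origin. Let $\mu$ be its Fourier transform, a complex on $\A^1\times\bV^*=T_{y_0}^*(Y/B)$. Put $\mu_1=\mu|_{\xi=1}\langle-1\rangle$, a complex on $\mathsf f+\bV^*$. Specialization and Fourier transform are $t$-exact and commute with duality, and $\{\xi=1\}$ is a slice for the action of $\Gm$. Complexes invariant under $\Ga$ contribute to $\mu$ only at $\xi=0$. So $\cF\mapsto\mu_1$ is $t$-exact and commutes with duality, with $\psi$ and $\psi^{-1}$ interchanged.

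\emph{Step 2: the restrictions of $\Sp\widetilde P$ and $\widetilde P$ to $\A^1\times0$ agree.} The complex $\Sp\widetilde P$ is the nearby cycles at $\tau=0$ of the pull-back of $\widetilde P$ by $(x,v)\mapsto(\tau x,\tau v)$. By equivariance we may replace this map by $(x,v)\mapsto(x,(\tau^{1+j}v_j)_j)$. Thus $\Sp\widetilde P$ is a specialization along $\A^1\times0$ with positive weights. If all weights are $1$, the claim is property (SP5) of \cite{Ver}. In general, let $\pi$ be the finite map that raises each coordinate of $\bV_j$ to the power $1+j$. The weighted specialization of $\pi_*\pi^*\widetilde P$ is the direct image of the ordinary specialization of $\pi^*\widetilde P$. Since $\widetilde P$ is a direct summand of $\pi_*\pi^*\widetilde P$, the claim follows. By Fourier inversion,
\begin{equation}\label{inv}
P|_0\cong R\Gamma_c(\mathsf f+\bV^*,\mu_1)\langle d+h\rangle,
\end{equation}
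where cohomology is taken relative to $B$.

\emph{Step 3: $\mu$ is supported on nilpotent Higgs fields.} Write $u$ for the coordinates on $\A^1\times\mathcal V$ and $\zeta$ for the dual coordinates. We claim that $\mu$ is the restriction to $u=0$ of the nearby cycles at $\tau=0$ of
\[ \widetilde P(u)\otimes\cL_\psi(\zeta(u)/\tau). \]
To see this, blow up $u=\tau=0$ and use proper base change. On the affine part of the exceptional divisor the nearby cycles are $\Sp\widetilde P\otimes\cL_\psi(\zeta(\cdot))$. Near a point of its hyperplane at infinity we have $\zeta(u)/\tau=\zeta'\cdot u_i/\tau$, where $\zeta'$ is a coordinate on which the other factor does not depend, and $\tau/u_i$ vanishes at the point. The nearby cycles vanish there, because the extension by zero of $\cL_\psi(ab)$ to $\A^1\times\mathbb P^1$ is universally locally acyclic over $\mathbb P^1$ \cite[Th\'eor\`eme 2.4.4]{KL}. This proves the claim.

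If $\zeta_0$ is not nilpotent, Proposition \ref{nilp} shows that $(u,\zeta)\mapsto(\zeta(u),\zeta)$ is universally locally acyclic for $\widetilde P$ near $(0,\zeta_0)$. The nearby cycles of $\cL_\psi(a/\tau)$ on the $a$-line are zero. So $\mu$ vanishes at $\zeta_0$.

\emph{Step 4: conclusion.} Kostant's isomorphism $N\times\mathfrak s\cong\mathsf f+\mathfrak b$ holds in our characteristic \cite[\S3.2]{Ric}. It is $\Gm$-equivariant, and $\mathsf f$ is the only nilpotent element of the slice $\mathfrak s$. Twisting by $\cM$ and taking sections, we find that the nilpotent elements of $\mathsf f+\bV^*$ form one free $\mathfrak U$-orbit.

The complex $\mu$ is $\mathfrak U$-equivariant. Indeed, by smooth base change, $\Sp\widetilde P$ is the restriction to one normal space of the specialization along the whole orbit of the base point in $\Bun_{MZ}$. The latter is equivariant for the structure group of $\Bun_{MZ}\to Y$. Therefore $\mu_1=Q\boxtimes\Ql\langle h\rangle$ on the orbit $\mathfrak U\cdot\mathsf f$, for a complex $Q$ on $B$. Now \eqref{inv} gives $P|_0=Q\langle d\rangle$, that is, $\cW(\cF)=Q$. The theorem follows from Step 1.
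\end{proof}

When $B$ is a point and the data are defined over a finite field, the isomorphism commutes with a power of Frobenius. So $\cW$ takes a pure Hecke-lisse $\psi$-complex to a pure complex of the same weight.

\begin{corollary}\label{nearby}
Let $B$ be a curve, and let $\Psi$ denote nearby cycles at a point $0\in B$. Let $\cF$ be a $\psi$-complex on the generic fibre of $Y$ such that $H_V(\cF)\cong\cF\boxtimes\mathcal E_V$ for all irreducible $V$, with $\mathcal E_V$ lisse on all of $C^\circ$. Then $\cW(\Psi\cF)\cong\Psi\cW(\cF)$.
\end{corollary}

\begin{proof}
The proofs above are local near $y_0$ and use finitely many $V$. So we may spread $\cF$ out over a punctured neighbourhood of $0$. Let $j$ and $i$ be the open and closed immersions. Hecke functors commute with $j_!$, $j_*$ and $\D$, so $j_*\cF$ and $j_!\D\cF$ are Hecke-lisse. By Theorem \ref{stalk}, $i^!\cW(j_*\cF)=\D i^*\cW(j_!\D\cF)=0$. Thus $\cW(j_*\cF)=j_*\cW(\cF)$. The same holds after any finite base change of $B$, and after tensoring $\cF$ with a unipotent local system on the punctured base. These direct images compute nearby cycles.
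\end{proof}

\section{Constituents of eigensheaves}\label{s6}

Take $C=X$ and $Z=mS$. An \emph{eigensheaf} is a Weil $\psi$-complex $\cF$ with isomorphisms $H_V(\cF)\cong\cF\boxtimes\sigma_V$, for all representations $V$ of powers of $\hG$, compatible with Frobenius, permutations and fusion. The \emph{constituents} of a complex are the simple subquotients, over $\overline\F_q$, of its perverse cohomology sheaves. They are pure, so the decomposition theorem \cite{Sun} applies to their Hecke transforms.

We use external exterior powers, as in \cite{FGV}. Let $\Lambda^a_V(\cF)$ be the sign-isotypic part of the direct image of $H_{V^{\boxtimes a}}(\cF)$ along $U^a\to U^{(a)}$. On the main diagonal it restricts to $H_{\Lambda^aV}(\cF)$. Suppose that $V$ is irreducible of dimension $r>1$, so that $\Lambda^rV$ is trivial. Then an eigensheaf satisfies
\begin{equation}\label{wedge}
\Lambda_V^r(\cF)=\cF\boxtimes\mathcal E,
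\end{equation}
where $\mathcal E$ is the sign-isotypic part of the direct image of $\sigma_V^{\boxtimes r}$. Up to shift, $\mathcal E$ is a simple perverse sheaf on $U^{(r)}$. It has rank one on the main diagonal.

\begin{lemma}\label{cusp}
An eigensheaf $\cF$ is cuspidal and has quasi-compact support.
\end{lemma}

\begin{proof}
Pull $\cF$ back to $\Bun_{2Z}$ and translate it by any change of level structure. Let $\CT$ be the compactly supported constant term functor for a maximal parabolic subgroup with Levi factor $M$. The semi-infinite stratification gives $\CT\circ H_V$ a finite filtration, compatible with permutations. Its associated graded is $H^M_V\circ\CT$, up to shifts depending on the component \cite[\S4.3]{BG}.

Take $V$ irreducible, of dimension $r>1$, with highest weight a central cocharacter of $M$. Then $V|_{\widehat M}=V_1\oplus V_2$, where $V_1$ is the highest weight line. Suppose that $\CT(\cF)$ has a constituent $P$. By \eqref{wedge}, a shift of $P\boxtimes\mathcal E$ is a summand of $\Lambda^r_{V_1\oplus V_2}(P')$ for some constituent $P'$. The latter complex is a direct sum, according to the number of legs labelled by $V_1$. Only the term with one such leg is non-zero on the main diagonal. So $P\boxtimes\mathcal E$ occurs in that term.

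Fixing the other $r-1$ legs, we find that $P\boxtimes\sigma_V$ is a shifted summand of $H^M_{V_1}(Q)$ over an open subset of $U$, for some simple perverse sheaf $Q$. But $H^M_{V_1}$ is pull-back along a family of automorphisms. So $H^M_{V_1}(Q)$ is simple, and remains simple at each point of $U$. This contradicts $r>1$.

Thus all constant terms vanish. Outside a quasi-compact open substack, a bundle has a maximal parabolic reduction for which the fibre defining $\CT$ is the classifying stack of a unipotent group. The stalk of $\cF$ at such a bundle is a stalk of a constant term, so it is zero.
\end{proof}

\begin{lemma}\label{constit}
Let $P$ be a constituent of an eigensheaf $\cF$, and let $V$ be irreducible. Then $H_V(P)\cong P_V\boxtimes\sigma_V$ for a simple perverse sheaf $P_V$.
\end{lemma}

\begin{proof}
Let $r=\dim V>1$. Call a simple pure perverse sheaf $P$ \emph{special} if $P\boxtimes\mathcal E$ is a summand of $\Lambda^r_V(P)$. By intermediate extension, $P\boxtimes\sigma_V^{\boxtimes r}$ is then an $\mathfrak S_r$-equivariant summand of $H_V^r(P)$. If a shift of $P\boxtimes\mathcal E$ is a summand of $\Lambda_V^r(P')$ with $P'$ simple, then restriction to the main diagonal shows that $P'=P$ and that the shift is zero. So \eqref{wedge} shows that the constituents of $\cF$ are special.

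Let $P$ be special, and let $Q$ be a shifted simple summand of $H_V(P)$. Then $Q\boxtimes\sigma_V^{\boxtimes r}$ is an $\mathfrak S_r$-equivariant summand of $H_V^{r+1}(P)$. Suppose that $Q$ is not of the form $P'\boxtimes\sigma_V$. Then the $r+1$ translates of this summand under $\mathfrak S_{r+1}$ are pairwise non-isomorphic, so the induced $\mathfrak S_{r+1}$-equivariant object is a summand. On the main diagonal its sign-isotypic part is $Q\neq0$. This contradicts $\Lambda^{r+1}V=0$. Hence $H_V(P)=\Phi(P)\boxtimes\sigma_V$ for a semisimple complex $\Phi(P)$.

Hecke functors commute, so $\Phi(P)\boxtimes\mathcal E$ is a summand of $\Lambda^r_V\Phi(P)$. The simple summands of $\Phi(P)$ are therefore special, and we may iterate. We get $H_V^a(P)=\Phi^a(P)\boxtimes\sigma_V^{\boxtimes a}$, with an action of $\mathfrak S_a$ on $\Phi^a(P)$.

The only Schur functor of degree $r+1$ that kills $V$ is $\Lambda^{r+1}$. So the vanishing of $(\Phi^{r+1}(P)\otimes V^{\otimes(r+1)})^{\mathrm{sgn}}$ forces $\mathfrak S_{r+1}$ to act trivially on $\Phi^{r+1}(P)$. The operation $\Phi$ kills no non-zero object, because $V^*\otimes V$ contains the trivial representation. Hence $\mathfrak S_r$ acts trivially on $\Phi^r(P)$, and $\Phi^r(P)=H_{\Lambda^rV}(P)=P$. It follows that $\Phi(P)$ is a shift of a simple perverse sheaf. The shift is zero by the relative hard Lefschetz theorem.
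\end{proof}

\begin{proposition}\label{simple}
Let $\cF$ be an eigensheaf with $\cW(\cF)=\Ql$. Then $\cF$ is perverse, pure of weight $0$, and geometrically simple on each of the $|Z_{\hG}|$ components of $Y$.
\end{proposition}

\begin{proof}
We first note that a perverse eigensheaf $\cF'$ with $\cW(\cF')=0$ is zero. Indeed, by Lemma \ref{cusp} and Theorem \ref{mult} for $K_n$, its trace function over $\F_{q^n}$ is a multiple of that of $\cF$. Evaluating at $y_0$ shows that it vanishes, for every $n$.

By Lemma \ref{constit}, the Hecke functors are exact on the constituents of $\cF$, permute them, and preserve their weights. So the graded pieces of the weight filtrations on the ${}^pH^i(\cF)$ are eigensheaves. By Theorem \ref{stalk}, $\cW$ kills all of them except the one of degree $0$ and weight $0$. Thus $\cF$ is perverse and pure, hence geometrically semisimple.

Exactly one simple summand $P$ has $\cW(P)\ne0$, and it has multiplicity one. The sum of the distinct $P_V$ is a Frobenius-stable summand. It and its complement are eigensheaves, so the complement is zero. If $V''\subset V\otimes V'$, then $P_{V''}\cong(P_V)_{V'}$ by fusion. An irreducible representation with trivial central character occurs in some $V\otimes V^*$. So $P_V$ depends only on the central character of $V$, and there is one summand on each component.
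\end{proof}

\section{Construction of eigensheaves}\label{s7}

Let $\cF$ be a Hecke eigensheaf with eigenvalue $\tau$ on a curve $C^\circ$. A \emph{deformation structure} on $\cF$ consists of a finite-dimensional space $H$, a surjection $\varrho$ from $H$ onto the geometric cohomology group $H^1(C^\circ,\tau_{\hg})$, and a map of graded algebras $\varepsilon:\Lambda^*H\to\Ext^*(\cF,\cF)$ to the geometric Ext algebra. We require that
\begin{equation}\label{def}
H_V(\varepsilon(x))=\varepsilon(x)\boxtimes1+1\boxtimes\varrho(x)\qquad(x\in H),
\end{equation}
and that $\varrho$ and $\varepsilon$ be equivariant for the Galois group of the base field (for Frobenius, in the case of Weil sheaves).

\begin{theorem}\label{exist}
For large $m$ there is an eigensheaf $\cF$ for $\sigma$ with $\cW(\cF)=\Ql$ that has a deformation structure.
\end{theorem}

\subsection{The unramified case}\label{unram}
Let $C'$ be a smooth projective connected curve over an algebraically closed field of characteristic $p$. The conditions on $p$ in \cite[\S\S14.4.1 and D.1.1]{AGKRRV} hold when $p\nmid w$. By \cite[Theorem 1.3.9]{GR} and the full support theorem of \cite{OA}, there is an equivalence
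\[ \mathrm{Shv}_{\mathrm{Nilp}}(\Bun_G(C'))\cong\mathrm{IndCoh}_{\mathrm{Nilp}}(\mathrm{LS}^{\mathrm{restr}}_{\hG}(C')). \]
It is linear over quasi-coherent sheaves, and takes the vacuum Whittaker coefficient to global sections. Compact objects on the left are constructible \cite[Theorem 1.1.7]{GR}.

Let $\tau$ be a local system with Zariski dense monodromy. It defines a smooth point of $\mathrm{LS}^{\mathrm{restr}}_{\hG}$, with tangent space $H=H^1(C',\tau_{\hg})$. The direct image of $\Ql$ from this point corresponds to a constructible Hecke eigensheaf $\cF_\tau$ whose Whittaker coefficient has rank one. The Ext algebra of the skyscraper gives $\varepsilon$, and linearity gives \eqref{def}.

The sheaf $\cF_\tau$ is also the result of applying Beilinson's projector for $\tau$ to the vacuum Poincar\'e sheaf; see \cite[\S15]{AGKRRV} and \cite[\S1]{GR}. The projector is built from Hecke functors, from $\tau$, and from direct images along powers of $C'$. So if $C'$ and $\tau$ are defined over a perfect subfield, the same is true of $\cF_\tau$ and its eigensheaf structure, and $\varepsilon$ is Galois-equivariant.

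\subsection{Change of level}\label{change}
Let $(C,Z)$ be as in \S\ref{level}, over a perfect field, and let $C'$ be the normalization of $C$. Let $\mathfrak B$ classify $G$-bundles on $C^\circ$ with an isomorphism to $E_0$ on the punctured formal neighbourhood of $C'-C^\circ$. It depends only on $C^\circ$. We have $\Bun_Z=\mathfrak B/J$, where $J$ is the group of automorphisms of $E_0$ on the formal neighbourhood of $Z$ that are trivial on $Z$. As in \S\ref{s2}, $J=J^-J^+$, the character $\chi$ is trivial on $J^-$, and $J^+$ acts transitively on the $N$-bundles in $\mathfrak B$.

Given two level groups, we can pull a complex back to the quotient of $\mathfrak B$ by their intersection, and then average it over the second group against $\chi$. These functors commute with the Hecke functors over $C^\circ$. We use two of them.
\begin{enumerate}
\item[(i)] We have $\Bun_G(C')=\mathfrak B/J_0$, where $J_0$ is the group of formal automorphisms of $\rho^\vee(\omega_{C'})$. Then $J^-\subset J_0$ and $J_0^+\subset J^+$. The map from $J^+/J_0^+$ to the stack of $\omega$-twisted $N$-bundles on $C'$ is smooth, with affine spaces as fibres. So the $!$-stalk at $y_0$ of the $*$-average of a complex on $\Bun_G(C')$ is its vacuum Whittaker coefficient, up to shift and twist.
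\item[(ii)] Let $J'$ be the level group for $C'$ and a large multiple of $C'-C^\circ$. Then $J'^-\subset J^-$ and $J^+\subset J'^+$. The $!$-average of a $\psi$-complex from level $J$ to level $J'$ has the same $*$-stalk at the base point, up to shift and twist. Indeed, $J'^+$ is the product of $J^+$ and the global sections in $J'^+$, on which $\chi$ is trivial. So the integrand is constant on $J'^+/J^+$.
\end{enumerate}

\subsection{A degenerating cover}
Choose $k$ divisible by $p$ and by the orders of all the inertia images. For $v\in S$, choose a separable Eisenstein polynomial $Q_v$ of degree $k$ over $K_v$ such that $\sigma$ is unramified over the extension that it defines. For $M$ large, put $\cL=\cO_X(MS)$, with canonical section $b$. Choose $a_j\in H^0(X,\cL^j)$ such that $y^k+\sum_j a_jy^{k-j}$ is very close to $Q_v$ at each $v\in S$, in local trivializations. Let $B=\A^1$, with coordinate $s$ and generic point $\eta_B$. Let $C\to B$ be the family of curves in the total space of $\cL$ defined by
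\[ P=y^k-b^{k-1}y+\sum_{j=1}^ks^ja_jy^{k-j}=0, \]
and let $Z$ be the divisor of $\partial P/\partial y$.

The special fibre $C_0$ is geometrically the union of $k$ copies of $X$, which all meet above $S$ and are disjoint elsewhere. We identify $X$ with the copy $y=0$. On $C_0$ we have $\partial P/\partial y=-b^{k-1}$. For $s\ne0$, the substitution $y\mapsto sy$ turns the equation into
\begin{equation}\label{pencil}
y^k+\sum_ja_jy^{k-j}-s^{1-k}b^{k-1}y=0.
\end{equation}
By Krasner's lemma this defines the same extension at $v$ as $Q_v$. Hence $C_s$ is geometrically integral, and the pull-back $\tau$ of $\sigma$ to it is everywhere unramified. The hypotheses of \S\ref{level} hold, and $\tau$ is lisse on $C^\circ$, which lies over $U$.

The generic fibre is regular. This is clear away from the base points of the pencil \eqref{pencil}. Above $S$ the polynomial is Eisenstein. At the other base points we have $y=0$, and the derivative $a_{k-1}-s^{1-k}b^{k-1}$ is non-zero. So, over the perfect closure of $\F_q(s)$, the normalization $C'$ of the generic fibre is smooth and is universally homeomorphic to that fibre.

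\begin{proof}[Proof of Theorem \ref{exist}]
Start with the sheaf $\cF_\tau$ on $\Bun_G(C')$ and apply \S\ref{change}(i). We get a Hecke eigensheaf on the generic fibre of $Y$ whose $!$-stalk at $y_0$ has rank one. By Theorem \ref{stalk}, so does its $*$-stalk.

Take nearby cycles at $s=0$, with the Weil structure given by a lift of Frobenius. Nearby cycles commute with the Hecke functors over $C^\circ$, so we get an eigensheaf for $(C_0,Z_0)$. Its stalk at $y_0$ has rank one by Corollary \ref{nearby}. Apply \S\ref{change}(ii), and restrict to the base point on the components of the normalization other than $X$. After a shift and a twist by a character of $\Frob^{\mathbb Z}$, we obtain an eigensheaf $\cF$ for $\sigma$ with $\cW(\cF)=\Ql$.

The map $\varepsilon$ and the relation \eqref{def} are carried along by all these functors. Here $\varrho$ is the specialization map
\[ H=H^1(C_{\overline\eta_B},\tau_{\hg})=H^1(C_0,\Psi\tau_{\hg})\longrightarrow H^1(\overline U,\sigma_{\hg}), \]
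with geometric cohomology throughout. It remains to show that $\varrho$ is surjective. Dually, we show that $H^1_c(\overline U,\sigma_{\hg})\to H$ is injective.

The kernel of $H^1_c(C_0^\circ,\tau_{\hg})\to H$ is the image of $\bigoplus_x(R^0\Psi\tau_{\hg})_x$, where $x$ runs over the singular points of $C_0$. This map factors through the direct sum of the inertia invariants on the $k$ branches at each $x$. That sum injects into $H^1_c(C_0^\circ,\tau_{\hg})$, because $H^0(\overline U,\sigma_{\hg})=0$. Since $C_0$ is reduced, the Milnor fibre at $x$ is connected. So a section of $\tau_{\hg}$ over it vanishes as soon as it vanishes on one branch. An element of the kernel that lies in $H^1_c(\overline U,\sigma_{\hg})$ vanishes on $k-1\geq1$ branches at each $x$. It is therefore zero.
\end{proof}

\section{The adjoint $L$-value}\label{s8}

Fix $\cF$ as in Theorem \ref{exist}. Let $\varphi_n$ be the multiple of its trace function over $\F_{q^n}$ with $\varphi_n(1)=1$. By Lemma \ref{cusp} and Theorem \ref{mult}, $\varphi_n$ spans the space $e_m\cA_\sigma$ for $K_n$. Put
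\[ c_n=\frac{\|\varphi_n\|^2}{|Z_{\hG}|\,q^{n(d-h)}L_n}. \]

\subsection{Divisibility from deformations}

\begin{proposition}\label{rec}
We have $\lim_{n\to\infty}c_n=1$. There are finitely many $b_i\in\mathbb Q$ and $\alpha_i\in\mathbb C^\times$ such that $c_n=\sum_ib_i\alpha_i^n$ for all $n\ge1$.
\end{proposition}

\begin{proof}
By Proposition \ref{simple}, $\cF$ is perverse and pure of weight $0$. So the trace function of $\D\cF$ is the complex conjugate of that of $\cF$. The latter has absolute value $q^{-n(d-h+1)/2}$ at $y_0$. Since $Y$ is a $\Ga$-torsor over $\Bun_Z$, the trace formula gives
\begin{equation}\label{norm}
q^{-n(d-h)}\|\varphi_n\|^2=\sum_i(-1)^i\tr\bigl(\Frob^n\mid H^i_c(Y_{\overline\F_q},\cF\otimes\D\cF)\bigr).
\end{equation}
The sum is finite, since $\cF$ has quasi-compact support and $Y$ has unipotent stabilizers. The group $H^i_c$ is dual to $E^{-i}$, where $E=\Ext^*(\cF,\cF)$, and has weights at most $i$. It vanishes for $i>0$. For $i=0$ it has dimension $|Z_{\hG}|$, with trivial Frobenius action. Since $L_n\to1$, we get $c_n\to1$.

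The semisimple part of Frobenius acts on $H$ and on the algebra $E$, compatibly with $\varrho$ and $\varepsilon$. Choose a complement $H'$ to $\ker\varrho$ that is stable under it. We claim that $E$ is a free module over $\Lambda^*H'$.

Take $V=\hg$. The functor $H_V$ gives a homomorphism of algebras
\[ E\to E\otimes H^*(\overline U,\End\sigma_V),\qquad z\mapsto a(z)\otimes1+\partial z, \]
where $\partial z\in E\otimes H^1(\overline U,\End\sigma_V)$. The endomorphism $a$ is injective, because the identity functor is a retract of $H_{V^*}H_V$ at any point of $U$. So $a$ is an automorphism of $E$. By \eqref{def}, it fixes $\varepsilon(x)$ for $x\in H$.

Let $x\in H'$ be non-zero, and suppose that $\varepsilon(x)z=0$ with $z$ homogeneous. Applying $H_V$ gives $a(z)\otimes\varrho(x)=\pm\varepsilon(x)\partial z$. The image of $\varrho(x)$ in $H^1(\overline U,\End\sigma_V)$ is non-zero, as $\hg$ is a direct summand of $\End V$. Hence $a(z)\in\varepsilon(x)E$, and so $z\in\varepsilon(x)E$. Thus multiplication by each non-zero element of $H'$ makes $E$ an exact complex. A finite graded module over an exterior algebra with this property is free \cite[\S3]{AAH}. This proves the claim.

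Therefore $E$ and $\Lambda^*H^1(\overline U,\sigma_{\hg})\otimes(E/H'E)$ have the same Frobenius eigenvalues in each degree. By \eqref{Ln} and \eqref{norm}, $|Z_{\hG}|c_n$ is the alternating sum of the $(-n)$-th powers of the eigenvalues on $E/H'E$.
\end{proof}

\subsection{Divisibility from congruences}
The Hecke eigenvalues of $\varphi_1$ lie in a number field, and determine those of every $\varphi_n$. Since the eigenspaces are lines, there is a Galois number field $F$ containing $q^{1/2}$, all values of all the $\varphi_n$, and all the $L_n$.

\begin{proposition}\label{int}
There is a finite set $\Sigma$ of primes of $F$ such that $c_n^{-1}$ is integral outside $\Sigma$ for every $n\geq1$.
\end{proposition}

\begin{proof}
The parameter $\sigma$ lies in a compatible system $(\sigma_\lambda)$ with Zariski dense images \cite[Theorem 6.5]{BHKT}. For all but finitely many $\lambda$, the reduction of $\Ad\sigma_\lambda$ is absolutely irreducible on $\pi_1(\overline U)$ \cite{BGP}. Let $\Sigma$ consist of the exceptions and the primes dividing $pw$. Fix $\lambda\notin\Sigma$ and $n$. Let $\cO$ be the ring of integers in a large finite extension of $F_\lambda$. We work over $K_n$, at a level that fixes $\varphi_n$.

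First, there is an integral spherical Hecke operator $t$ that kills the non-cuspidal spectrum and acts on $\varphi_n$ by a unit. Indeed, that spectrum lies in finitely many families induced from proper Levi subgroups. Each family gives a finite homomorphism from the Hecke algebra over $\cO$ to the ring of functions on a torus over $\cO$. Suppose that its kernel lies in the maximal ideal of $\varphi_n$ modulo $\lambda$. By lying over, $\overline\sigma_\lambda$ then has the same Satake parameters as a parameter with values in a proper Levi subgroup. This contradicts the irreducibility of $\Ad\overline\sigma_\lambda$.

Let $\delta$ be the $(J_m,\psi_m)$-equivariant function supported on the double coset of $1$, with $\delta(1)=1$. Then $t\delta$ is an $\cO$-valued cusp form. Its inner product with $\varphi_n$ is a unit, since that of $\delta$ is $q^{-nh}$.

Let $\mathcal B$ be the localization at $\overline\sigma_\lambda$ of the algebra of excursion operators on $\cO$-valued cusp forms. Let $\mathfrak p$ be the kernel of its character $\mathcal B\to\cO$ on $\varphi_n$. The residual parameter is irreducible and has trivial centralizer in the adjoint group. So $\mathcal B$ is a quotient of the universal deformation ring of $\overline\sigma_\lambda$ on $\pi_1(U_{\F_{q^n}})$ \cite[\S\S4 and 8]{BHKT}. Hence $\mathfrak p/\mathfrak p^2$ is a quotient of the Pontryagin dual of
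\[ H^1\bigl(U_{\F_{q^n}},\hg\otimes\cO[1/\ell]/\cO\bigr)=\bigl(H^1(\overline U,\hg_\cO)\otimes\cO[1/\ell]/\cO\bigr)^{\Frob^n}. \]
The equality uses residual irreducibility, which also shows that $H^1(\overline U,\hg_\cO)$ is free. By \eqref{Ln}, this module has the same length as $\cO/L_n$.

The Fitting ideal of the $\mathcal B$-module $\mathfrak p$ annihilates $\mathfrak p$, and its image in $\cO$ is the Fitting ideal of $\mathfrak p/\mathfrak p^2$. So some $\nu\in\mathcal B$ annihilates $\mathfrak p$ and acts on $\varphi_n$ by $L_n$. Then $\nu t\delta$ is an $\cO$-valued eigenform with parameter $\sigma$. By Theorem \ref{mult} it equals $\beta\varphi_n$, and $\beta=(\nu t\delta)(1)\in\cO$. Orthogonal projection onto $\varphi_n$ is given on cusp forms by a Hecke operator, so it commutes with $\nu$. Taking inner products with $\varphi_n$ now gives $\beta\|\varphi_n\|^2\in L_n\cO^\times$. Thus $c_n^{-1}\in\cO$.
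\end{proof}

\subsection{Deduction of the main theorem}

\begin{theorem}\label{main}
Let $G$ be a split adjoint group over $K$, with Weyl group of order prime to $p$. Let $\sigma:\Gamma_K\to\hG(\Ql)$ be continuous and almost everywhere unramified, with Zariski dense image and finite local monodromy. Then there is exactly one irreducible space of cusp forms $\Pi$ with parameter $\sigma$ and generic local components. It is globally generic and satisfies \eqref{LM}.
\end{theorem}

\begin{proof}
Each irreducible summand of the representation generated by $\varphi_1$ contributes to $e_m\cA_\sigma$, which is a line. So $\varphi_1$ generates an irreducible representation $\Pi$. It is globally generic, since $W(\varphi_1)=1$. Uniqueness follows from Theorem \ref{mult}, applied to larger sets $S$.

The linear recurrence $c_n$ takes values in $F$, so the numbers $\alpha_i$ in Proposition \ref{rec} may be taken algebraic. Hence $c_n$ is integral outside a finite set of primes independent of $n$. By Proposition \ref{int}, all the $c_n$ lie in one finitely generated subgroup of $F^\times$. By P\'olya's theorem, in the form proved by B\'ezivin \cite{Bez}, a linear recurrence with values in such a group is a geometric progression on each residue class modulo some integer. Since $c_n\to1$, each of these progressions is constant and equal to $1$. In particular $c_1=1$, and \eqref{LM} follows from Lemma \ref{reduce}.
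\end{proof}

\section{Application to local packets}\label{s9}

\begin{corollary}\label{local}
Let $G$ be a split adjoint group over a local field $F$ of characteristic $p$, with Weyl group of order prime to $p$. Every irreducible parameter $\tau:W_F\to\hG(\mathbb C)$ is the Genestier--Lafforgue parameter of a generic supercuspidal representation of $G(F)$.
\end{corollary}

\begin{proof}
The parameter $\tau$ has finite image. By \cite[Theorem 5.2]{BHT}, which uses no hypothesis on the trace formula, there are a global function field $K$, a non-empty finite set $S$ of places with completion $F$, and a Zariski dense parameter $\sigma$ that is unramified outside $S$ and restricts to $\tau$ at each $v\in S$. Let $\Pi$ be given by Theorem \ref{main}. Then $\Pi_v$ is generic and has parameter $\tau$. It is supercuspidal because $\tau$ is irreducible and local parameters are compatible with parabolic induction.
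\end{proof}

\end{document}
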